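# Pointwise convergence and return times for two commuting transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T,S$ be commuting measure-preserving transformations. We prove that the averages $\frac1N\sum_{n\le N}f(T^nx)g(S^nx)$ converge almost everywhere, with a sharp bound on their fluctuations. We also prove that, for all real $\alpha,\beta$ and almost every $x$, the sequence $f(T^{\lfloor\alpha n\rfloor}x)g(S^{\lfloor\beta n\rfloor}x)$ is a universally good weight for the pointwise ergodic theorem. This contains Krause's extensions of Bourgain's double recurrence and return times theorems.

## 1. Introduction

All transformations are invertible and measure-preserving, unless stated otherwise. A *system* is a probability space with such a transformation. For commuting $T,S$ put
$$\mathcal A_N(f,g)(x)=\frac1N\sum_{n=1}^N f(T^nx)\,g(S^nx).$$

### Known results

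Bourgain [B] proved that $\mathcal A_N(f,g)$ converges a.e. for bounded $f,g$ when $T$ and $S$ are powers of one transformation. His return times theorem [BFKO] says that, for a.e. $x$, the sequence $f(T^nx)$ is a good weight for the pointwise ergodic theorem in every other system. Krause [K] extended these two theorems to
$$\frac1N\sum_{n\le N}f(T^{\lfloor\alpha n\rfloor}x)\,g(T^{\lfloor\gamma n\rfloor}x)
\quad\text{and}\quad
\frac1N\sum_{n\le N}f(T^{\lfloor\gamma n\rfloor}x)\,h(R^{\lfloor\alpha n\rfloor}y),$$
with $\alpha\in\mathbb R$, $\gamma\in\mathbb Q$ and bounded functions. (The statements in [K] allow $\sigma$-finite measures. For merely bounded functions the measure must be finite, as the shift on $\mathbb Z$ shows.)

More is known for powers of one transformation. Zorin-Kranich [Z] proved that $f(T^{an}x)g(T^{bn}x)$ is a.e. a good weight, for integers $a,b$. Do, Oberlin and Palsson [DOP] bounded the $r$-variation of the averages for large $r$. Becker and Durcik [BD] reached every $r>2$; see also Zeng and Fan [ZF].

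For a general commuting pair, norm convergence is due to Conze and Lesigne [CL], and norm-variation bounds to Durcik, Kovač, Škreb and Thiele [DKST]. Pointwise convergence was known for distal systems [DS], and for polynomial iterates of distinct degrees [KMPWW]. Pointwise convergence of $\mathcal A_N$ in general is a long-standing problem. It is named as a motivation in [K] and, to my knowledge, has remained open.

### New results

For a family of numbers $b=(b_t)$ indexed by a subset of $(0,\infty)$, let
$$\Delta_J(b)=\sup_{s_1\le t_1\le s_2\le\dots\le s_J\le t_J}\ \sum_{j=1}^J|b_{t_j}-b_{s_j}|,
\qquad
V^r(b)=\sup_{K,\ t_0<\dots<t_K}\Big(\sum_{k=1}^K|b_{t_k}-b_{t_{k-1}}|^r\Big)^{1/r}.$$
Let $\mathcal N_\lambda(b)$ be the supremum of the numbers of non-overlapping intervals $[s,t]$ with $|b_t-b_s|\ge\lambda$.

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $T,S$ be commuting transformations of a $\sigma$-finite space $(X,\mu)$, and let $f,g\in L^3(\mu)$. Write $\mathcal A=(\mathcal A_N(f,g))_{N\ge1}$. Then for all $J\ge1$,*
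$$\|\Delta_J(\mathcal A)\|_{3/2}\le C\sqrt J\,\|f\|_3\|g\|_3. \tag{1}$$
*Consequently, for all $r>2$ and $\lambda>0$,*
$$\|V^r(\mathcal A)\|_{3/2}\le \frac{Cr}{r-2}\|f\|_3\|g\|_3,
\qquad
\big\|\lambda\,\mathcal N_\lambda(\mathcal A)^{1/2}\big\|_{L^{3/2,\infty}}\le C\|f\|_3\|g\|_3. \tag{2}$$
*In particular, $\mathcal A_N(f,g)$ converges almost everywhere.*

**Theorem B.** *Let $T,S$ be commuting transformations of a probability space $(X,\mu)$, and let $\alpha,\beta\in\mathbb R$. Let $p,q,s\in[1,\infty]$ satisfy $\frac1p+\frac1q+\frac1s\le1$, and let $f\in L^p(\mu)$, $g\in L^q(\mu)$. There is a set $X'$ of full measure such that, for every $x\in X'$, every $\gamma\in\mathbb R$, every system $(Y,\nu,R)$ and every $h\in L^s(\nu)$, the averages*
$$\frac1N\sum_{n=1}^N f(T^{\lfloor\alpha n\rfloor}x)\,g(S^{\lfloor\beta n\rfloor}x)\,h(R^{\lfloor\gamma n\rfloor}y)$$
*converge for $\nu$-a.e. $y$.*

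Krause's first theorem is the case $S=T$, $h=1$, $\beta\in\mathbb Q$. His second is the case $g=1$, after intersecting the sets $X'$ over $\alpha\in\mathbb Q$. The theorem of [Z] is the case $S=T$, $\alpha,\beta\in\mathbb Z$, $\gamma=1$. As far as I know, (1) and the endpoint jump inequality in (2) are new even for $S=T^{-1}$.

**Sharpness.** With $h=1$, Theorem B gives a.e. convergence of $\mathcal A_N(f,g)$ whenever $1/p+1/q\le1$. This range is optimal: take $T=S$ ergodic and $f,g\ge0$ with $fg\notin L^1$.

The factor $\sqrt J$ in (1) is also optimal. Write $e(u)=e^{2\pi iu}$. Let $T$ rotate $\mathbb T^J$ by $(\xi_1,\dots,\xi_J)$, and take $g=1$ and $f=J^{-1/2}\sum_l e(x_l)$, so that $\|f\|_3\le\|f\|_4\le2^{1/4}$. If $N_0,1/\xi_1,N_1,\dots,1/\xi_J,N_J$ increase fast enough, then $\mathcal A_{N_j}$ is uniformly as close as we wish to $J^{-1/2}\sum_{l>j}e(x_l)$. Hence $\Delta_J(\mathcal A)\ge\sqrt J/2$.

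### Method and credit

The analytic method comes from OpenAI's 2026 manuscripts on the triangular Hilbert transform [O], which give maximal and $r$-variation bounds ($r>2$) for truncations of the odd kernel $1/u$. I owe to that work the cubic matrix energy, its dissipation under heat flow with unequal widths, the trace inequality, and the idea of paying for changes of the dual function with maximal functions. I cite [O] from memory and use no result from it. The versions needed here are proved in Sections 2–4.

Three further steps lead to Theorems A and B.

1. Off-centre Gaussians give control of an averaging kernel of *nonzero mean* (Section 4).
2. The dissipation bounds a Littlewood–Paley $g_\lambda^*$-function, which removes the smoothing with no loss in $J$ (Section 5).
3. A generic sequence that is a good weight for its own limiting process is a good weight for every system (Section 7). This uses the layering argument of [BFKO]. Applying the bilinear theorem on a self-joining, as we do to check the hypothesis, is an idea from [Z].

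**Conventions.** By linearity we take all functions real. We write $\lesssim$ for inequality up to an absolute constant. For a kernel $\kappa$ on $\mathbb R$ put $\kappa_t(u)=t^{-1}\kappa(u/t)$. Let
$$\rho(u)=(2\pi)^{-1/2}e^{-u^2/2},\qquad \theta=\rho'.$$
For functions on $\mathbb R^2$, $M_1$ and $M_2$ denote the centred Hardy–Littlewood maximal operators in the first and second variables.

## 2. Matrix inequalities

All matrices are real. Write $\langle Y,Z\rangle=\operatorname{tr}(Y^TZ)$, let $|Z|$ be the Hilbert–Schmidt norm, and let $\|Z\|$ be the operator norm. Put
$$\Phi(R)=\operatorname{tr}\big((RR^T)^{3/2}\big)=\operatorname{tr}\big((R^TR)^{3/2}\big)\le|R|^3.$$
This is the cube of the Schatten 3-norm. It is convex, with gradient $3(RR^T)^{1/2}R$. The $i$th rows of $(RR^T)^{1/2}$ and of $R$ have the same Euclidean length. Convexity and Cauchy–Schwarz therefore give
$$\Phi(R)-\Phi(\tilde R)\le3\sum_{i,j}|\mathrm{row}_iR|\;|\mathrm{col}_jR|\;|R_{ij}-\tilde R_{ij}|. \tag{3}$$

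For positive semidefinite $P,Q$ with eigenvalues $\lambda_i,\mu_j$, define
$$q_{P,Q}(Z)=\sup_Y\big\{2\langle Z,Y\rangle-\langle P^{1/2}Y+YQ^{1/2},Y\rangle\big\}
=\sum_{i,j}\frac{Z_{ij}^2}{\sqrt{\lambda_i}+\sqrt{\mu_j}}. \tag{4}$$
Here the entries of $Z$ are taken in orthonormal eigenbases of $P$ and $Q$, and $0/0=0$. Write $q_P=q_{P,P}$. The square root is operator monotone, so
$$P\le cP',\quad Q\le cQ'\quad\Longrightarrow\quad q_{P',Q'}\le\sqrt c\;q_{P,Q}. \tag{5}$$

Suppose $Z$ is symmetric and $-cP\le Z\le cP$. Then at $s=0$,
$$\frac{d}{ds}\operatorname{tr}\big((P+sZ)^{3/2}\big)=\frac32\operatorname{tr}(P^{1/2}Z),
\qquad
\frac{d^2}{ds^2}\operatorname{tr}\big((P+sZ)^{3/2}\big)=\frac32\,q_P(Z). \tag{6}$$
To see the second formula, restrict to the range of $P$ and note that the derivative $Y$ of $(P+sZ)^{1/2}$ solves $P^{1/2}Y+YP^{1/2}=Z$. Under the same hypothesis,
$$|\operatorname{tr}(P^{1/2}Z)|\le c\operatorname{tr}(P^{3/2}),\qquad q_P(Z)\le c^2\operatorname{tr}(P^{3/2}). \tag{7}$$
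Indeed, $Z=P^{1/2}Z'P^{1/2}$ with $\|Z'\|\le c$, and $\lambda_i\lambda_j/(\sqrt{\lambda_i}+\sqrt{\lambda_j})\le\frac14(\lambda_i^{3/2}+\lambda_j^{3/2})$.

**Lemma 1.** *Let $A_v,D_v$, $v\in\mathbb Z/3$, be square matrices of the same size, with $\|D_v\|\le c$. Put*
$$q_v=q_{A_{v-1}A_{v-1}^T,\;A_v^TA_v}(A_{v-1}D_vA_v).$$
*Then $|\operatorname{tr}(D_0A_0D_1A_1D_2A_2)|\le2c\,(q_0+q_1+q_2)$.*

*Proof.* Take singular value decompositions $A_v=U_v\Sigma_vV_v^T$. Replacing $A_v$ by $\Sigma_v$ and $D_v$ by $V_{v-1}^TD_vU_v$ changes neither the trace, nor $q_v$, nor $\|D_v\|$. So assume $A_0,A_1,A_2$ are diagonal, with entries $a_i,b_j,d_k\ge0$. The trace is
$$\sum_{i,j,k}a_ib_jd_k\,(D_0)_{ki}(D_1)_{ij}(D_2)_{jk},$$
and
$$q_0=\sum_{k,i}\frac{d_k^2a_i^2}{d_k+a_i}(D_0)_{ki}^2,\qquad q_1=\sum_{i,j}\frac{a_i^2b_j^2}{a_i+b_j}(D_1)_{ij}^2.$$

Split the triple sum according to which of $a_i,b_j,d_k$ is largest, breaking ties in this order. In the first part, for fixed $i$, the pair $(j,k)$ ranges over a product set. Using $\|D_2\|\le c$, that part is at most
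$$c\sum_ia_i\Big(\sum_{j:\,b_j\le a_i}b_j^2(D_1)_{ij}^2\Big)^{1/2}\Big(\sum_{k:\,d_k\le a_i}d_k^2(D_0)_{ki}^2\Big)^{1/2}\le c\,(q_1+q_0)$$
in absolute value. The last step uses the arithmetic–geometric mean inequality and $ab^2\le2a^2b^2/(a+b)$ for $b\le a$. The other two parts are bounded in the same way by $c(q_1+q_2)$ and $c(q_2+q_0)$. ∎

## 3. The energy

Fix a *grid*, that is, finitely many disjoint bounded intervals $I_1,\dots,I_n$ of positive length. A *step function* on $\mathbb R^2$ is constant on each $I_i\times I_j$ and zero elsewhere. We identify it with its $n\times n$ matrix of values; $\|F\|_3$ always means the $L^3(\mathbb R^2)$ norm. The constants in our results do not depend on the grid.

For $t>0$ and $p\in\mathbb R$ define the diagonal matrices
$$W(t,p)=\operatorname{diag}\Big(\int_{I_i}\rho_t(x-p)\,dx\Big),\qquad
\Theta(t,p)=\operatorname{diag}\Big(\int_{I_i}\theta_t(x-p)\,dx\Big).$$
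Then $W$ is positive definite, $\partial_tW=t\,\partial_p^2W$, and $\Theta=-t\,\partial_pW$.

Let $F,G$ be step functions and $0<\varepsilon\le1$. For $p=(p_1,p_2,p_3)$, write $\partial_v=\partial/\partial p_v$ and put
$$W_1=W(t,p_1),\qquad W_2=W(\varepsilon t,p_2),\qquad W_3=W(t,p_3),$$
$$A=W_1^{1/2}FW_2^{1/2},\qquad B=W_2^{1/2}GW_3^{1/2},\qquad R=[\,A^T\ \ B\,],$$
$$Z=W_1^{1/2}F\,\Theta(\varepsilon t,p_2)\,G\,W_3^{1/2}=-\varepsilon t\,\partial_2(AB).$$
Let $\Pi$ be the plane $p_1+p_2+p_3=0$, with measure $dp=dp_1dp_2=dp_2dp_3=dp_1dp_3$. Define
$$E_\varepsilon(F,G;t)=\int_\Pi\big(\Phi(R)+\Phi(A)+\Phi(B)\big)\,dp,
\qquad
\mathcal D_\varepsilon(F,G;t)=\int_\Pi q_{AA^T,B^TB}(Z)\,dp.$$
Exchanging $p_1$ and $p_3$ shows that $E_\varepsilon(F,G;t)=E_\varepsilon(G^T,F^T;t)$.

**Lemma 2.** *Uniformly in $t>0$ and $0<\varepsilon\le1$,*
$$0\le E_\varepsilon(F,G;t)\lesssim\|F\|_3^3+\|G\|_3^3,
\qquad
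\mathcal D_\varepsilon(F,G;t)\le-t\,\partial_tE_\varepsilon(F,G;t).$$

*Proof.* The integrand of $E_\varepsilon$ is $\lesssim|A|^3+|B|^3$. We have
$$|A|^2=\iint F(x,y)^2\rho_t(x-p_1)\rho_{\varepsilon t}(y-p_2)\,dx\,dy. \tag{8}$$
Jensen's inequality gives $\int_\Pi|A|^3\,dp\le\|F\|_3^3$, and similarly for $B$. This proves the first claim.

*Regularity.* Regard $\Phi(R)$ as a function of three positive diagonal matrices $W_1,W_2,W_3$. The rank of $R$ does not depend on them, so the nonzero eigenvalues of $RR^T$ stay locally away from zero. By the holomorphic functional calculus, $\Phi(R)$ is smooth. Let $h_{uv}$ be its second differential in the variables $W_u,W_v$, evaluated on $(\partial_uW_u,\partial_vW_v)$.

For fixed $W_2$, the matrix $RR^T=A^TA+BB^T$ is linear in the pair $(W_1,W_3)$. For fixed $W_1,W_3$, the matrix $R^TR$ is linear in $W_2$. So (6) gives
$$h_{11}=\tfrac32q_{RR^T}\big(\partial_1(A^TA)\big),\quad
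h_{33}=\tfrac32q_{RR^T}\big(\partial_3(BB^T)\big),\quad
h_{22}=\tfrac32q_{R^TR}\big(\partial_2(R^TR)\big). \tag{9}$$
It also shows that the Hessian in $(W_1,W_3)$ is positive semidefinite, whence
$$2|h_{13}|\le h_{11}+h_{33}. \tag{10}$$

The grid is bounded. Hence $\partial_vW_v$ and $\partial_v^2W_v$ are entrywise $O(1+|p|)W_v$ and $O((1+|p|)^2)W_v$, locally uniformly in $t$. By (7) and (10), all derivatives used below are $O((1+|p|)^2)\Phi(R)$. Moreover $\Phi(R)\le|R|^3$ has Gaussian decay on $\Pi$, by (8) and its analogue for $B$. This justifies differentiating under the integral and integrating by parts.

*The heat identity.* The chain rule and the heat equation give
$$t^{-1}\partial_t\Phi(R)=(\partial_1^2+\varepsilon^2\partial_2^2+\partial_3^2)\Phi(R)-h_{11}-\varepsilon^2h_{22}-h_{33}.$$
Each $\partial_u-\partial_v$ is tangent to $\Pi$. Therefore $\int_\Pi\partial_u\partial_v\Phi(R)\,dp$ is the same for all pairs $(u,v)$, and equals $\int_\Pi h_{13}\,dp$. Using (10),
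$$\begin{aligned}
t^{-1}\partial_t\int_\Pi\Phi(R)
&=\int_\Pi\big((2+\varepsilon^2)h_{13}-h_{11}-h_{33}-\varepsilon^2h_{22}\big)\\
&\le\varepsilon^2\int_\Pi\big(\tfrac12(h_{11}+h_{33})-h_{22}\big).
\end{aligned}\tag{11}$$

Apply the equality in (11) with $G$ replaced by $0$. The terms with an index 3 then vanish, and we get
$$t^{-1}\partial_t\int_\Pi\Phi(A)\le-\frac32\int_\Pi q_{A^TA}\big(\partial_1(A^TA)\big)\le-\int_\Pi h_{11}.$$
The last step uses (5), (9) and $A^TA\le RR^T$. In the same way, $t^{-1}\partial_t\int_\Pi\Phi(B)\le-\int_\Pi h_{33}$. Adding these two bounds to (11) gives
$$-t\,\partial_tE_\varepsilon\ge(\varepsilon t)^2\int_\Pi h_{22}.$$

Finally,
$$R^TR=\begin{pmatrix}AA^T&AB\\(AB)^T&B^TB\end{pmatrix}\le2\begin{pmatrix}AA^T&0\\0&B^TB\end{pmatrix}.$$
Apply (5), and keep only the two off-diagonal blocks in the sum (4). This yields $h_{22}\ge\frac3{\sqrt2}\,q_{AA^T,B^TB}(\partial_2(AB))$, which proves the second claim. ∎

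Put $\mathcal MF=(M_1(F^2)+M_2(F^2))^{1/2}$. The maximal theorem on $L^{3/2}$ gives $\|\mathcal MF\|_3\lesssim\|F\|_3$.

**Lemma 3.** *For step functions $F,\tilde F,G$ and every $t>0$,*
$$E_\varepsilon(F,G;t)-E_\varepsilon(\tilde F,G;t)\le6\iint|F-\tilde F|(x,y)\,\mathcal MF(x,y)\,\big(\mathcal MF(x,y)+\mathcal MG(y,-x-y)\big)\,dx\,dy.$$

*Proof.* For $y\in I_j$, row $j$ of $R$ has length $(W_2)_{jj}^{1/2}\,r(y,p)$. For $x\in I_i$, column $i$ of the block $A^T$ has length $(W_1)_{ii}^{1/2}\,c(x,p)$. Here
$$r(y,p)^2=\int F(x',y)^2\rho_t(x'-p_1)\,dx'+\int G(y,z)^2\rho_t(z-p_3)\,dz,$$
$$c(x,p)^2=\int F(x,y')^2\rho_{\varepsilon t}(y'-p_2)\,dy'.$$
Apply (3) to $R$ and to $A^T$; the term $\Phi(B)$ does not change. The difference of energies is at most
$$6\iint|F-\tilde F|(x,y)\int_\Pi r(y,p)\,c(x,p)\,\rho_t(x-p_1)\rho_{\varepsilon t}(y-p_2)\,dp\,dx\,dy.$$
The inner integral is an expectation in which $p_1,p_2,p_3$ are Gaussian with means $x$, $y$, $-x-y$. Convolutions of Gaussians are Gaussian, and Gaussian averages are dominated by the maximal function at their centre. Thus
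$$\mathbb E\,r^2\le M_1(F^2)(x,y)+M_2(G^2)(y,-x-y),\qquad \mathbb E\,c^2\le M_2(F^2)(x,y).$$
Cauchy–Schwarz finishes the proof. ∎

## 4. Smooth averages

For $\kappa\in L^1(\mathbb R)$ put
$$\mathcal B[\kappa](x,z)=\int F(x,y)G(y,z)\,\kappa(x+y+z)\,dy,
\qquad
\Lambda(\kappa;H)=\iint\mathcal B[\kappa](x,z)H(z,x)\,dx\,dz.$$
Hölder's inequality on each plane $x+y+z=u$ gives
$$|\Lambda(\kappa;H)|\le\|\kappa\|_1\|F\|_3\|G\|_3\|H\|_3. \tag{12}$$
In this section $\varepsilon=1/\sqrt3$, and
$$\mathcal E(H;t)=E_\varepsilon(F,G;t)+E_\varepsilon(G,H;t)+E_\varepsilon(H,F;t).$$

**Lemma 4.** *Let $|b|\le1$ and $\psi(u)=\rho'''(u-b)$. For step functions $F,G,H$,*
$$|\Lambda(\psi_t;H)|\lesssim-t\,\partial_t\mathcal E(H;t).$$

*Proof.* Write $(F_0,F_1,F_2)=(F,G,H)$, with indices mod 3. Let $p_0+p_1+p_2=-bt/2$, and set $p_v'=p_v+bt/2$. Then
$$(p_{v-1},p_v',p_{v+1})\in\Pi\ \text{ for each }v,\qquad p_0'+p_1'+p_2'=bt.$$
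Put $V_v=W(t,p_v)$ and
$$A_v=V_v^{1/2}F_vV_{v+1}^{1/2},\qquad D_v=V_v^{-1/2}\,\Theta(\varepsilon t,p_v')\,V_v^{-1/2}.$$
Since $\varepsilon<1$ is fixed, $\rho_{\varepsilon t}(u-bt/2)+|\theta_{\varepsilon t}(u-bt/2)|\lesssim\rho_t(u)$. Hence $\|D_v\|\lesssim1$ and $W(\varepsilon t,p_v')\le CV_v$.

Consider the matrices $A,B,Z$ of Section 3 for the pair $(F_{v-1},F_v)$ at the point $(p_{v-1},p_v',p_{v+1})$. They satisfy
$$Z=A_{v-1}D_vA_v,\qquad AA^T\le CA_{v-1}A_{v-1}^T,\qquad B^TB\le CA_v^TA_v.$$
By (5), the quantity $q_v$ in Lemma 1 is $\lesssim q_{AA^T,B^TB}(Z)$. Integrate over the plane $p_0+p_1+p_2=-bt/2$ and use Lemmas 1 and 2:
$$\int|\operatorname{tr}(D_0A_0D_1A_1D_2A_2)|\,dp\lesssim\sum_v\mathcal D_\varepsilon(F_{v-1},F_v;t)\le-t\,\partial_t\mathcal E(H;t).$$

The trace equals
$$\iiint F(x_0,x_1)G(x_1,x_2)H(x_2,x_0)\prod_v\theta_{\varepsilon t}(x_v-p_v')\,dx_0\,dx_1\,dx_2.$$
Integrating the last product over $p$ gives the threefold convolution of $\theta_{\varepsilon t}$, evaluated at $x_0+x_1+x_2-bt$. Since $3\varepsilon^2=1$, this is $\varepsilon^3\psi_t(x_0+x_1+x_2)$. So the integral of the trace is $\varepsilon^3\Lambda(\psi_t;H)$. ∎

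We now construct an averaging kernel. The function $\rho''(u+b)-\rho''(u-b)$ is odd and Schwartz, so
$$\phi^b(u)=\frac{\rho''(u+b)-\rho''(u-b)}{2bu}$$
is Schwartz. As $b\to0$ it converges in the Schwartz topology to $\rho'''(u)/u=(3-u^2)\rho(u)$, whose integral is $2$. Fix once and for all $b\in(0,1]$ with $\int\phi^b\ne0$, and put $\phi=\phi^b/\int\phi^b$.

Then $\int\phi=1$. Also $-t\,\partial_t\phi_t=((u\phi)')_t$, and $(u\phi)'$ is a constant multiple of $\rho'''(u+b)-\rho'''(u-b)$. Integrating Lemma 4 against $dt/t$ gives
$$|\Lambda(\phi_t-\phi_s;H)|\lesssim\mathcal E(H;s)-\mathcal E(H;t)\qquad(0<s<t). \tag{13}$$

**Proposition 5.** *For step functions $F,G$ and all $J\ge1$,*
$$\big\|\Delta_J(\mathcal B[\phi_t]:t>0)\big\|_{3/2}\lesssim\sqrt J\,\|F\|_3\|G\|_3.$$

*Proof.* Normalize $\|F\|_3=\|G\|_3=1$. By continuity in $t$ and monotone convergence, we may restrict $t$ to a finite set $t_0<\dots<t_K$, provided the bound does not depend on this set. At each point choose intervals and signs attaining $\Delta_J$. This gives measurable functions $\sigma_k(z,x)\in\{0,\pm1\}$, with $\sigma_0=0$, such that
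$$\Delta_J=\sum_{k=1}^K\sigma_k\,\mathcal B[\phi_{t_k}-\phi_{t_{k-1}}],\qquad\sum_{k=1}^K|\sigma_k-\sigma_{k-1}|\le2J.$$
Let $h\ge0$ with $\|h\|_3\le J^{-1/2}$, and put $H_k=\sigma_kh$. Then
$$H_0=0,\qquad|H_k|\le h,\qquad\sum_{k=1}^K|H_k-H_{k-1}|\le2Jh. \tag{14}$$
By duality it suffices to show that (14) and $\|h\|_3\le J^{-1/2}$ imply
$$\sum_{k=1}^K|\Lambda(\phi_{t_k}-\phi_{t_{k-1}};H_k)|\lesssim1. \tag{15}$$

These hypotheses are preserved if we average $h$ and all $H_k$ over the cells of a grid and set them to zero off the grid. Take finer and larger grids for which $F,G$ remain step functions. The averaged functions converge in $L^3$, so by (12) we may assume that $h$ and the $H_k$ are step functions.

By (13) and $\mathcal E\ge0$, the left side of (15) is at most a constant times
$$\sum_{k=1}^K\big(\mathcal E(H_k;t_{k-1})-\mathcal E(H_k;t_k)\big)
\le\mathcal E(0;t_0)+\sum_{k=1}^K\big(\mathcal E(H_k;t_{k-1})-\mathcal E(H_{k-1};t_{k-1})\big).$$
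The first term is $\lesssim1$ by Lemma 2. For the sum, apply Lemma 3 to $E_\varepsilon(H,F;t)$ and to $E_\varepsilon(G,H;t)=E_\varepsilon(H^T,G^T;t)$. The bound in that lemma does not depend on $t$. By (14), the sum is
$$\lesssim J\iint h(z,x)\,\mathcal Mh(z,x)\,\big(\mathcal Mh(z,x)+\mathcal MF(x,-x-z)+\mathcal MG(-x-z,z)\big)\,dx\,dz.$$
By Hölder's inequality this is $\lesssim J\|h\|_3^2(\|h\|_3+2)\lesssim1$. ∎

## 5. The sharp cut-off

For $a\in L^2(\mathbb R)$ define
$$U_a(\tau,u)=\int a(v)\,\theta_\tau(v-u)\,dv,\qquad
\omega(\tau,u)=\frac1\tau\Big(1+\frac{|u|}\tau\Big)^{-7/4},$$
$$g_a(\tau)^2=\int U_a(\tau,u)^2\,\omega(\tau,u)\,du,\qquad
\mathcal G(a)^2=\int_0^\infty g_a(\tau)^2\,\frac{d\tau}\tau.$$
Thus $\mathcal G(a)$ is a Littlewood–Paley $g^*_{7/4}$-function of $a$, evaluated at the origin. For step functions $F,G$ put
$$a_{x,z}(u)=F(x,u-x-z)\,G(u-x-z,z),$$
so that $\mathcal B[\kappa](x,z)=\int a_{x,z}\,\kappa$.

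**Proposition 6.** $\ \|\mathcal G(a_{x,z})\|_{L^{3/2}(dx\,dz)}\lesssim\|F\|_3\|G\|_3$.

*Proof.* Normalize $\|F\|_3=\|G\|_3=1$, and abbreviate $U_{x,z}=U_{a_{x,z}}$. Let $0<\varepsilon\le1$. By (4), $q_{AA^T,B^TB}(Z)\ge|Z|^2/(|A|+|B|)$. So Lemma 2 gives
$$\int_0^\infty\!\!\int_\Pi\frac{|Z|^2}{|A|+|B|}\,dp\,\frac{dt}t\lesssim1. \tag{16}$$
From the definition of $Z$, for $p\in\Pi$,
$$|Z|^2=\iint U_{x,z}\big(\varepsilon t,(x-p_1)+(z-p_3)\big)^2\,\rho_t(x-p_1)\rho_t(z-p_3)\,dx\,dz.$$

Keep only the region $|x-p_1|\le t$, $|z-p_3|\le t$. There $|p_2+x+z|\le2t$, and hence
$$\rho_t(x'-p_1)\,\rho_{\varepsilon t}(y'-p_2)\lesssim\varepsilon^{-1}\rho_{2t}(x'-x)\,\rho_{2t}(y'+x+z).$$
By (8) and its analogue for $B$, in this region $|A|+|B|\lesssim\varepsilon^{-1/2}m(x,z)$, where
$$m(x,z)=\big(M_1M_2(F^2)(x,-x-z)\big)^{1/2}+\big(M_1M_2(G^2)(-x-z,z)\big)^{1/2}.$$
Note that $m>0$ and $\|m\|_3\lesssim1$.

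The convolution of $\rho_t1_{[-t,t]}$ with itself is $\gtrsim t^{-1}1_{[-t,t]}$. Integrating in $p_1,p_3$ and substituting $\tau=\varepsilon t$, we deduce from (16) that
$$\iint\frac1{m(x,z)}\int_0^\infty\!\!\int_{|u|\le\tau/\varepsilon}U_{x,z}(\tau,u)^2\,\frac{du\,d\tau}{\tau^2}\,dx\,dz\lesssim\varepsilon^{-3/2}.$$
Multiply by $\varepsilon^{7/4}$ and sum over $\varepsilon=2^{-l}$, $l\ge0$. This gives $\iint\mathcal G^2/m\lesssim1$. Finally, by Hölder's inequality,
$$\iint\mathcal G^{3/2}\le\Big(\iint\frac{\mathcal G^2}m\Big)^{3/4}\Big(\iint m^3\Big)^{1/4}\lesssim1.\qquad∎$$

**Lemma 7.** *Let $k=1_{[0,1]}-\phi$. For every $a\in L^2(\mathbb R)$,*
$$V^2\Big(\int a\,k_t:t>0\Big)\lesssim\mathcal G(a).$$

*Proof.* Call $\kappa$ *admissible* if $\int\kappa=0$ and
$$|\kappa(u)|\lesssim(1+|u|)^{-5},\qquad
\big\|(1+|u|)\big(\kappa(u+h)-\kappa(u)\big)\big\|_{L^2(du)}\lesssim|h|^{1/2}+|h|. \tag{17}$$
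For $|h|\ge1$ the second bound follows from the first.

*Step 1: a bound for admissible kernels.* Plancherel's theorem gives
$$\int a\kappa=2\int_0^\infty\!\!\int U_a(\tau,u)\,U_\kappa(\tau,u)\,du\,\frac{d\tau}\tau.$$

For $\tau\le1$, write $U_\kappa(\tau,u)=\int(\kappa(u+h)-\kappa(u))\theta_\tau(h)\,dh$. Minkowski's inequality gives $\|(1+|u|)U_\kappa\|_{L^2(du)}\lesssim\tau^{1/2}$. Since $\omega^{-1}\le\tau^{-3/4}(1+|u|)^2$, we obtain $\int U_\kappa^2\,\omega^{-1}du\lesssim\tau^{1/4}$.

For $\tau\ge1$, write $U_\kappa(\tau,u)=\int\kappa(v)(\theta_\tau(v-u)-\theta_\tau(-u))\,dv$. By the mean value theorem, the difference in this integrand is $O\big((1+|v|)^3\tau^{-2}(1+|u|/\tau)^{-2}\big)$. Hence $\int U_\kappa^2\,\omega^{-1}du\lesssim\tau^{-2}$.

Apply Cauchy–Schwarz in $u$, with $a(2^j\cdot)$ in place of $a$. We get
$$\Big|\int a\,\kappa_{2^j}\Big|\lesssim\beta_j:=\int_0^\infty g_a(2^j\tau)\min(\tau^{1/8},\tau^{-1})\,\frac{d\tau}\tau. \tag{18}$$
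Cauchy–Schwarz in $\tau$ gives $\sum_{j\in\mathbb Z}\beta_j^2\lesssim\mathcal G(a)^2$.

*Step 2: the kernels we need are admissible.* Clearly $k_t$ is admissible, uniformly for $1\le t\le2$. We claim the same for $\sum_ic_i(k_{t_i}-k_{t_{i-1}})$, whenever $1\le t_0<\dots<t_n\le2$ and $\sum c_i^2\le1$. Its mean is zero, and
$$k_{t_i}-k_{t_{i-1}}=t_i^{-1}1_{(t_{i-1},t_i]}-(t_{i-1}^{-1}-t_i^{-1})1_{[0,t_{i-1}]}-\int_{t_{i-1}}^{t_i}\partial_t\phi_t\,dt.$$
The last two terms satisfy (17) with constant $O(t_i-t_{i-1})$, and these constants can be summed.

The remaining function $\chi=\sum_ic_it_i^{-1}1_{(t_{i-1},t_i]}$ is bounded by $1$ and supported in $[1,2]$. At most two indices contribute to $\chi(u+h)-\chi(u)$ for each $u$. So $\int|\chi(u+h)-\chi(u)|^2du\le2\sum_ic_i^2\cdot2|h|\le4|h|$. This proves the claim.

*Step 3: summation.* Put $b_t=\int a\,k_t$. By (18), Step 2 and duality in $\ell^2$, both $\sup|b_t|$ and the 2-variation of $b$ on $[2^j,2^{j+1})$ are $\lesssim\beta_j$. Given an increasing sequence of times, bound the increments inside each such interval by the 2-variation there. Bound each remaining increment by the values at its two ends. Each dyadic interval is used at most twice in this way. Thus $V^2(b)^2\lesssim\sum_j\beta_j^2\lesssim\mathcal G(a)^2$. ∎

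The functional $\Delta_J$ is subadditive, and $\Delta_J\le\sqrt J\,V^2$. Since $t^{-1}1_{[0,t]}=\phi_t+k_t$, Propositions 5 and 6 and Lemma 7 give, for all step functions $F,G$,
$$\big\|\Delta_J\big(\mathcal B[t^{-1}1_{[0,t]}]:t>0\big)\big\|_{3/2}\lesssim\sqrt J\,\|F\|_3\|G\|_3. \tag{19}$$

## 6. Proof of Theorem A

**Passing to $\mathbb Z^2$.** Let $\mathsf f,\mathsf g$ be finitely supported functions on $\mathbb Z^2$. Put
$$c_n(i,k)=\mathsf f(i,n-i-k)\,\mathsf g(n-i-k,k),\qquad \mathsf A_N=\frac1N\sum_{n=1}^Nc_n.$$
By Hölder's inequality, $\|c_n\|_{3/2}\le\|\mathsf f\|_3\|\mathsf g\|_3$ for every $n$.

Take $F(x,y)=\mathsf f(\lfloor x\rfloor,\lceil y\rceil)$ and $G(y,z)=\mathsf g(\lceil y\rceil,\lfloor z\rfloor)$. Up to null sets these are step functions. For $\xi,\zeta\in(0,\frac12)$, direct integration gives
$$\mathcal B[N^{-1}1_{[0,N]}](i+\xi,k+\zeta)=\mathsf A_N(i,k)+(\xi+\zeta)\,d_N(i,k),\qquad d_N=\frac{c_0-c_N}N.$$
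We have
$$\Delta_J(d)\le2\sqrt J\Big(\sum_Nd_N^2\Big)^{1/2}\le2\sqrt J\Big(\sum_N|d_N|^{3/2}\Big)^{2/3}.$$
As $\sum N^{-3/2}<\infty$, the $\ell^{3/2}(\mathbb Z^2)$ norm of this is $\lesssim\sqrt J\|\mathsf f\|_3\|\mathsf g\|_3$. So (19) implies
$$\|\Delta_J(\mathsf A_N:N\ge1)\|_{\ell^{3/2}(\mathbb Z^2)}\lesssim\sqrt J\,\|\mathsf f\|_3\|\mathsf g\|_3. \tag{20}$$

**Calderón transference.** Fix $L\ge1$ and $x\in X$. On $[-3L,3L]^2$ put
$$\mathsf f(i,j)=f(T^{i+j}S^{-i}x),\qquad\mathsf g(j,k)=g(T^{-k}S^{j+k}x),$$
and set both functions to zero elsewhere. Since $T$ and $S$ commute,
$$\mathsf A_N(i,k)=\mathcal A_N(f,g)(T^{-k}S^{-i}x)\qquad\text{for }|i|,|k|,N\le L.$$
Raise (20) to the power $3/2$, integrate in $x$, and use Cauchy–Schwarz. This gives
$$(2L+1)^2\,\|\Delta_J(\mathcal A_N:N\le L)\|_{3/2}^{3/2}\lesssim J^{3/4}(6L+1)^2\,\|f\|_3^{3/2}\|g\|_3^{3/2}.$$
Letting $L\to\infty$ proves (1).

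**Consequences.** Along any increasing sequence of times, the $J$th largest increment is at most $\Delta_J/J$. Grouping the increments dyadically by rank gives
$$V^r\le\sum_{l\ge0}2^{l/r}\,2^{-l}\Delta_{2^l}.$$
Since $\sum_l2^{l(1/r-1/2)}\lesssim r/(r-2)$, the first bound in (2) follows.

If $\mathcal N_\lambda\ge J$, then $\Delta_J\ge\lambda J$. Chebyshev's inequality gives
$$\mu\{\mathcal N_\lambda\ge J\}\lesssim\Big(\frac{\|f\|_3\|g\|_3}{\lambda\sqrt J}\Big)^{3/2},$$
which is the second bound. Finally, a sequence of finite $r$-variation converges. ∎

## 7. Proof of Theorem B

Call a bounded sequence $(a_n)_{n\ge1}$ *good* if $\frac1N\sum_{n\le N}a_nh(R^ny)$ converges a.e. for every system $(Y,\nu,R)$ and every bounded $h$. We use two elementary facts.

- Trigonometric polynomials are good, by Birkhoff's theorem for the product of $R$ with a rotation. This does not need $R$ to be invertible.
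- Among bounded sequences, the good ones are closed for the seminorm $\|a\|_*=\limsup_N\frac1N\sum_{n\le N}|a_n|$.

For real sequences write $\langle a,b\rangle_N=\frac1N\sum_{n=1}^Na_nb_n$, and let $(\sigma a)_n=a_{n+1}$.

### 7.1. A quantitative orthogonality criterion

The next lemma is the argument of [BFKO] with a fixed error parameter.

**Lemma 8.** *For each $\eta\in(0,1)$ there is $\delta>0$ with the following property. Let $c$ be a real sequence and $L\ge1$. Suppose that $\langle c,c\rangle_N\le2$ for $N\ge L$, and that for every $M\ge L$ the set*
$$D_M=\Big\{k\ge0:\max_{L\le N\le M}|\langle c,\sigma^kc\rangle_N|>\delta\Big\}$$
*has upper density less than $\delta$. Then for every system $(Y,\nu,R)$ and every real $h$ with $|h|\le1$,*
$$\nu\Big\{y:\limsup_N\Big|\frac1N\sum_{n\le N}c_nh(R^ny)\Big|>\eta\Big\}\le\eta.$$

*Proof.* Fix an integer $J>40\eta^{-4}$ and put $\delta=\eta/(12J)$. Suppose the conclusion fails. Choose successively $L\le L_1<M_1<L_2<\dots<L_J<M_J$, each sufficiently large, so that:

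(i) there is a set $Y_0$ with $\nu(Y_0)>\eta$ such that, for each $y\in Y_0$ and $j\le J$, some $N\in[L_j,M_j]$ satisfies $|\sum_{n\le N}c_nh(R^ny)|>\eta N$;

(ii) if $j<l$ and $N\ge L_l$, then $M_j\le\delta N$ and $|D_{M_j}\cap[0,N]|\le\delta N$.

Let $K=M_J$. Averaging over $y$, we find a point $y$ for which $P=\{1\le k\le K:R^ky\in Y_0\}$ has at least $\eta K$ elements. For $k\in P$, let $N_j(k)\in[L_j,M_j]$ be a length supplied by (i) at $R^ky$.

For $j=J,J-1,\dots,1$ we construct a family $\mathcal I_j$ of disjoint intervals $(k,k+N_j(k)]\subset[1,2K]$. Suppose the families $\mathcal I_l$ with $l>j$ are given. Call $k\in P$ *allowed* if, for every interval $(k',k'+N']$ in these families, either

- $(k,k+M_j]$ is disjoint from it, or
- $(k,k+M_j]$ is contained in it and $k-k'\notin D_{M_j}$.

By (ii), each such interval excludes at most $2M_j+\delta N'\le3\delta N'$ values of $k$. In total at most $6J\delta K=\eta K/2$ values are excluded, so at least $\eta K/2$ are allowed.

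Select the least allowed $k$, then the least allowed integer that is at least $k+N_j(k)$, and so on. Let $\mathcal I_j$ consist of the corresponding intervals. The sets $[k,k+N_j(k))$ cover all allowed integers, so $\mathcal I_j$ has total length at least $\eta K/2$.

Define $u_j(k+n)=\pm c_n$ on each interval $(k,k+N_j(k)]$ of $\mathcal I_j$, and $u_j=0$ elsewhere. Choose the sign on each interval to make its correlation with $m\mapsto h(R^my)$ positive. Then
$$\sum_mu_j(m)h(R^my)\ge\frac{\eta^2K}2,\qquad\sum_mu_j(m)^2\le4K,\qquad\Big|\sum_mu_j(m)u_l(m)\Big|\le2\delta K\quad(j<l).$$
The last bound holds because the starting points in $\mathcal I_j$ are allowed. Sum the first bound over $j$ and apply Cauchy–Schwarz on $[1,2K]$:
$$\tfrac12J\eta^2K\le\sqrt{2K}\,\big(4JK+2\delta J^2K\big)^{1/2}\le K\sqrt{10J}.$$
This forces $J\le40\eta^{-4}$, a contradiction. ∎

### 7.2. Testing a sequence on its own process

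Let $\Omega=[-1,1]^{\mathbb N}$. A point $a\in\Omega$ is *generic* for a measure $\lambda$ if $\frac1N\sum_{n\le N}\delta_{\sigma^na}\to\lambda$ weakly. In that case $\lambda$ is $\sigma$-invariant.

**Proposition 9.** *Suppose $a\in\Omega$ is generic for $\lambda$, and $\langle a,b\rangle_N$ converges for $\lambda$-a.e. $b$. Then $a$ is good.*

*Proof.* Let $\varsigma$ be the spectral measure on $\mathbb T$ of the stationary process $(b_n)$. For finite sums,
$$\int\Big|\sum z_nb_n\Big|^2d\lambda(b)=\int\Big|\sum z_ne(n\xi)\Big|^2d\varsigma(\xi). \tag{21}$$
For a sequence $c$ write $\hat c_N(\xi)=\frac1N\sum_{n\le N}c_ne(-n\xi)$.

*Existence of Fourier coefficients.* For fixed $M$,
$$\hat a_N(\xi)=\frac1N\sum_{k\le N}e(-k\xi)\,\widehat{(\sigma^ka)}_M(\xi)+O(M/N).$$
By Cauchy–Schwarz and genericity, $\limsup_N|\hat a_N(\xi)|^2\le\int|\hat b_M(\xi)|^2d\lambda(b)$. By (21), the right side tends to $\varsigma(\{\xi\})$ as $M\to\infty$. So $\hat a_N(\xi)\to0$ unless $\xi$ is an atom of $\varsigma$.

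By hypothesis and bounded convergence, $b\mapsto\langle a,b\rangle_N$ is Cauchy in $L^2(\lambda)$. By (21), $\hat a_N$ is Cauchy in $L^2(\varsigma)$, so it converges at every atom. Thus $\hat a(\xi)=\lim_N\hat a_N(\xi)$ exists for all $\xi$ and vanishes off a countable set.

*Removing finitely many frequencies.* Fix $\eta\in(0,1)$, and take $\delta$ from Lemma 8. Choose a finite set $\Xi=-\Xi$ with $\int_{\mathbb T\setminus\Xi}|\hat a|^2d\varsigma<\delta^3/4$. Put
$$w_n=\sum_{\xi\in\Xi}\hat a(\xi)e(n\xi),\qquad c=a-w.$$
These sequences are real and bounded, and $\hat c_N\to\hat a\,1_{\mathbb T\setminus\Xi}$ pointwise. It follows that
$$\sup_k|\langle c,\sigma^kw\rangle_N|\le\sum_{\xi\in\Xi}|\hat a(\xi)|\,|\hat c_N(-\xi)|\to0. \tag{22}$$
Expanding $\langle c+w,c+w\rangle_N\le1$ now gives $\limsup_N\langle c,c\rangle_N\le1$.

Since $w$ is a trigonometric polynomial, $\Psi(b)=\lim_N\langle c,b\rangle_N$ exists for $\lambda$-a.e. $b$. By (21) and bounded convergence,
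$$\int\Psi^2d\lambda=\int_{\mathbb T\setminus\Xi}|\hat a|^2d\varsigma<\delta^3/4.$$
Hence $\lambda\{|\Psi|\ge\delta/2\}<\delta$. We can therefore choose $L$ so large that
$$\lambda\Big\{b:\sup_{N\ge L}|\langle c,b\rangle_N|\ge\delta/2\Big\}<\delta,$$
and so that for $N\ge L$ we have $\langle c,c\rangle_N\le2$ and the supremum in (22) is at most $\delta/2$.

*Applying Lemma 8.* If $k\in D_M$, then $\sigma^ka$ lies in the closed set
$$\Big\{b:\max_{L\le N\le M}|\langle c,b\rangle_N|\ge\delta/2\Big\}.$$
This set has $\lambda$-measure less than $\delta$. By genericity and the portmanteau theorem, $D_M$ has upper density less than $\delta$. So Lemma 8 applies to $c$.

Let $(Y,\nu,R)$ be a system and $|h|\le1$. Since $w$ is good, the upper and lower limits of $\frac1N\sum_{n\le N}a_nh(R^ny)$ differ by at most $2\eta$ outside a set of measure at most $\eta$. As $\eta$ was arbitrary, $a$ is good. ∎

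### 7.3. Completion of the proof

**Step 1: bounded functions and $\alpha=\beta=\gamma=1$.** Let $|f|,|g|\le1$. Pass to the factor defined by
$$x\mapsto\big(f(T^iS^jx),\,g(T^iS^jx)\big)_{(i,j)\in\mathbb Z^2}.$$
We may then assume that $X$ is compact metric, that $T,S$ are commuting homeomorphisms, and that $f,g$ are continuous.

Apply Theorem A to pairs from a countable dense subset of $C(X)$. By the Stone–Weierstrass theorem, the weak limit
$$m_x=\lim_N\frac1N\sum_{n\le N}\delta_{(T^nx,\,S^nx)}$$
exists for a.e. $x$. The measure $m=\int\delta_x\otimes m_x\,d\mu(x)$ on $X^3$ is the weak limit of $\frac1N\sum_{n\le N}(\mathrm{id},T^n,S^n)_*\mu$. Since $T$ and $S$ commute, each of these measures is invariant under $T\times T\times T$ and $S\times S\times S$. Hence so is $m$.

Apply Theorem A to these two commuting transformations of $(X^3,m)$, with the functions $f(x)f(x')$ and $g(x)g(x'')$. For $\mu$-a.e. $x$, it shows that
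$$\frac1N\sum_{n\le N}f(T^nx)g(S^nx)\cdot f(T^nx')g(S^nx'')$$
converges for $m_x$-a.e. $(x',x'')$.

The map $\pi(x',x'')=(f(T^nx')g(S^nx''))_{n\ge1}$ is continuous and intertwines $T\times S$ with $\sigma$. So for a.e. $x$ the sequence $a=\pi(x,x)$ is generic for $\lambda=\pi_*m_x$, and $\langle a,b\rangle_N$ converges for $\lambda$-a.e. $b$. By Proposition 9, the sequence $f(T^nx)g(S^nx)$ is good for a.e. $x$.

**Step 2: real slopes.** On $X\times[0,1)^2$, with the product measure, define
$$\tilde T(x,u,v)=\big(T^{\lfloor u+\alpha\rfloor}x,\{u+\alpha\},v\big),\qquad
\tilde S(x,u,v)=\big(S^{\lfloor v+\beta\rfloor}x,u,\{v+\beta\}\big).$$
These transformations are invertible and measure-preserving, and they commute. By Step 1 and Fubini's theorem, for a.e. $x$ the sequence
$$a_n^{u,v}=f(T^{\lfloor u+\alpha n\rfloor}x)\,g(S^{\lfloor v+\beta n\rfloor}x)$$
is good for a.e. $(u,v)$.

Now $\lfloor u+\alpha n\rfloor\ne\lfloor\alpha n\rfloor$ exactly when $\{\alpha n\}\ge1-u$. The set of such $n$ has density $u$ if $\alpha$ is irrational. It is empty for small $u$ if $\alpha$ is rational. The same holds for $\beta$. Thus $\|a^{u,v}-a^{0,0}\|_*\to0$ as $u,v\downarrow0$, and $a^{0,0}$ is good.

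Fix such an $x$. Given $\gamma$, a system $(Y,\nu,R)$ and a bounded $h$, apply the goodness of $a^{0,0}$ to the transformation $(y,w)\mapsto(R^{\lfloor w+\gamma\rfloor}y,\{w+\gamma\})$ of $Y\times[0,1)$. For a.e. $y$, the averages $\frac1N\sum_{n\le N}a_n^{0,0}h(R^{\lfloor w+\gamma n\rfloor}y)$ converge for a.e. $w$. Letting $w\downarrow0$ as before gives convergence at $w=0$. This proves Theorem B for bounded functions.

**Step 3: unbounded functions.** For $K\in\mathbb N$ put $f^K=f\,1_{\{|f|>K\}}$. Suppose $p<\infty$ and $\alpha\ne0$. The sequence $\lfloor\alpha n\rfloor$ grows linearly in absolute value and takes each value at most $1+1/|\alpha|$ times. So Birkhoff's theorem gives, a.e.,
$$\limsup_N\frac1N\sum_{n\le N}|f^K|^p(T^{\lfloor\alpha n\rfloor}x)\le C_\alpha\,\mathbb E\big(|f^K|^p\,\big|\,\mathcal I_T\big)(x),$$
where $\mathcal I_T$ is the invariant $\sigma$-algebra. The right side is finite a.e. and decreases to $0$ a.e. as $K\to\infty$. If $\alpha=0$ or $p=\infty$, then for a.e. $x$ the sequence $f^K(T^{\lfloor\alpha n\rfloor}x)$ vanishes identically once $K$ is large. The same statements hold for $g$ and $h$.

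Let $X'$ be a set of full measure on which these statements hold for $f$ and $g$, and on which Step 2 holds for all the bounded pairs $(f-f^K,g-g^K)$. It does not depend on $\gamma$, $(Y,\nu,R)$ or $h$.

Let $x\in X'$. For a.e. $y$, the averages formed with $f-f^K$, $g-g^K$, $h-h^K$ converge for every $K$. By Hölder's inequality in $n$, the upper limit in $N$ of their distance from the original averages tends to $0$ as $K\to\infty$. Hence the original averages form a Cauchy sequence. ∎

## References

[BD] L. Becker and P. Durcik, *The shifted bilinear Hilbert transform*, arXiv:2603.20173.

[B] J. Bourgain, *Double recurrence and almost sure convergence*, J. Reine Angew. Math. 404 (1990), 140–161.

[BFKO] J. Bourgain, H. Furstenberg, Y. Katznelson and D. Ornstein, *Appendix on return-time sequences*, Publ. Math. IHÉS 69 (1989), 42–45.

[CL] J.-P. Conze and E. Lesigne, *Théorèmes ergodiques pour des mesures diagonales*, Bull. Soc. Math. France 112 (1984).

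[DOP] Y. Do, R. Oberlin and E. Palsson, *Variation-norm and fluctuation estimates for ergodic bilinear averages*, Indiana Univ. Math. J. 66 (2017).

[DS] S. Donoso and W. Sun, *Pointwise multiple averages for systems with two commuting transformations*, Ergodic Theory Dynam. Systems 38 (2018).

[DKST] P. Durcik, V. Kovač, K. A. Škreb and C. Thiele, *Norm variation of ergodic averages with respect to two commuting transformations*, Ergodic Theory Dynam. Systems 39 (2019).

[KMPWW] D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, *The multilinear circle method and a question of Bergelson*, Ann. of Math., to appear.

[K] B. Krause, *A unified approach to two pointwise ergodic theorems: double recurrence and return times*, arXiv:2501.06877.

[O] OpenAI, *The maximal triangular Hilbert transform at the symmetric point* and *Annular variation of the triangular Hilbert transform at the symmetric point*, manuscripts, 2026 (cited from memory).

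[ZF] Y. Zeng and D. Fan, *Variational estimates for the bilinear Hilbert transform*, arXiv:2611.20852.

[Z] P. Zorin-Kranich, *A double return times theorem*, arXiv:1506.05748.
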